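\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\scl}{scl}

\begin{document}

\title[The sharp gap for chains]{Explicit circle actions and the sharp gap for stable commutator length of chains in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every nonzero integral chain in a free group has stable commutator length at least $1/2$. The constant is optimal, and the result extends the Duncan--Howie gap theorem from elements to chains. The same bound holds in closed orientable hyperbolic surface groups and, for chains not supported in the factors, in free products of countable left orderable groups. The bound is certified by an action on the circle whose lift to the line has integer translation numbers, given by an explicit count.
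\end{abstract}

\maketitle

An (integral) chain in a group $G$ is a finite formal sum of elements of $G$ with integer coefficients, taken modulo the relations $hgh^{-1}=g$ and $g^n=ng$, for $n\in\ZZ$. Every chain can be written as $c=g_1+\dots+g_k$, and its stable commutator length is
\[
 \scl(c)=\liminf_{N\to\infty} \frac{q_N}{N},
\]
where $q_N$ is the least $q$ for which some element of the form $h_1g_1^Nh_1^{-1}\cdots h_kg_k^Nh_k^{-1}$ is a product of $q$ commutators, and $q_N=\infty$ if there is no such $q$ (see~\cite[Section~2.6]{calegari:scl}). In a free group, $\scl$ is a piecewise rational linear norm on the homologically trivial chains~\cite{calegari:rational}. Duncan and Howie~\cite{duncan-howie} proved in 1991 that every nontrivial \emph{element} $g$ of a free group satisfies $\scl(g)\geq 1/2$, with equality for commutators. Chen~\cite{chen} and Ivanov and Klyachko~\cite{ivanov-klyachko} extended this to the elements of a free product of torsion-free groups that are not conjugate into a factor. Heuer~\cite{heuer} extended it to right-angled Artin groups, using quasimorphisms that come from actions on the circle.

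The corresponding problem for \emph{chains}, whether the least positive value of $\scl$ in a free group is still $1/2$, has remained open. The best bound in the literature is $1/8$, due to Tao~\cite{tao}, who isolates a longest word of the chain by a counting quasimorphism. Chen and Heuer~\cite{chen-heuer:chains} obtained the bound $1/12$ for chains in free products that are not supported in the factors (see also~\cite{chen-heuer:orbifolds}). They also showed that the two problems really are different. In suitable right-angled Artin groups the gap for chains is arbitrarily small, although the gap for elements is $1/2$.

We show that the gap for chains in free groups is exactly $1/2$ (Theorem~\ref{t:free}), and obtain the same constant for closed orientable hyperbolic surface groups (Corollary~\ref{c:surface}) and for free products of countable left orderable groups (Theorem~\ref{t:products}). One consequence is a sharp restriction on relations among $n$th powers in a free group (Corollary~\ref{c:powers}).

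The method is the one \v{S}uni\'c~\cite{sunic} used to order free groups, later carried over to trees by Dicks and \v{S}uni\'c~\cite{dicks-sunic}. One plays ping-pong on the circle, lifts to the line, and follows the point $0$, keeping track only of its jumps. What matters here is that the resulting count makes all translation numbers \emph{integers}, so that a chain has $\scl$ at least $1/2$ as soon as its translation number is not zero. For a given chain we construct four such actions, and show that its translation number cannot vanish in all four. The choice of a longest word is borrowed from Tao. The use of the highest and the lowest axis over an edge comes from Duncan and Howie and from the stackings of Louder and Wilton~\cite{louder-wilton}.

\subsection*{An action on $S^1$ and its lift to $\RR$}

Let $G$ be a countable torsion-free group acting on a simplicial tree $T$ in such a way that no nontrivial element maps an edge to itself. The main example is a free group acting on its Cayley tree. An element $g$ of $G$ is either elliptic, meaning that it fixes a vertex, or hyperbolic, meaning that it translates its axis by a positive integer $\ell(g)$.

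A \emph{marking} of $T$ is a nonempty, countable, $G$-invariant set $M$ of interior points of edges, finitely many on each edge, together with the following $G$-invariant data. Every point of $M$, called a \emph{mark}, has a type, which is either \emph{floor} or \emph{ceiling}. Every mark has a direction along its edge. Finally, $M$ has a linear order $<$, for which we use the words below and above. Note that $G$ acts freely on $M$.

We associate an action on the line to every marking. The set $M\times\QQ$, ordered lexicographically, is countable, dense, and has no endpoints, so we may identify it with $\QQ\cap(0,1/2)$. The action of $G$ on the first coordinate extends continuously to $[0,1/2]$, and then uniquely to an action on $\RR$ by increasing homeomorphisms commuting with $x\mapsto -x$ and $x\mapsto x+1$. Denote by $\bar g$ the homeomorphism corresponding to $g$. It fixes $0$. For a mark $m$, put
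\[
 \alpha_m=(m,0), \qquad \beta_m=(m,1), \qquad I_m=[\alpha_m,\beta_m]\subset(0,1/2).
\]
The intervals $I_m$ are pairwise disjoint, they are ordered in the same way as the marks, and $\bar g(I_m)=I_{gm}$.

Next, choose increasing homeomorphisms $f_m$ of $\RR$, commuting with $x\mapsto x+1$, such that
\begin{alignat*}{3}
 &f_m=\mathrm{id} \text{ on } [\beta_m,1-\beta_m], \qquad && f_m(-\alpha_m)=\alpha_m, \qquad && \text{if $m$ is a floor},\\
 &f_m=\mathrm{id} \text{ on } [-\alpha_m,\alpha_m], \qquad && f_m(\beta_m)=1-\beta_m, \qquad && \text{if $m$ is a ceiling}.
\end{alignat*}
We make a piecewise linear choice for one mark in each orbit and set $f_{gm}=\bar g f_m\bar g^{-1}$ for the others.

Call the distance from $x$ to $\ZZ$ the \emph{height} of $x$. Call the points of $\ZZ$ \emph{floor poles} and the points of $\frac12+\ZZ$ \emph{ceiling poles}. Say that a floor $m$ \emph{catches} $x$ if the height of $x$ is below $I_m$, and that a ceiling $m$ catches $x$ if the height of $x$ is above $I_m$. The monotonicity of $f_m$ gives the following ping-pong rule, for $\sigma=\pm1$ and every $x$ whose height is not in $I_m$.
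\begin{itemize}
\item[(P)] If $m$ does not catch $x$, then $f_m^\sigma(x)=x$. If $m$ catches $x$, and $z$ is the pole nearest to $x$ among those of the same type as $m$, then $f_m^\sigma(x)$ lies strictly between $z$ and $z+\sigma/2$, and its height is in $I_m$.
\end{itemize}

For vertices $o$ and $o'$ of $T$, let $m_1,\dots,m_K$ be the marks on the geodesic from $o$ to $o'$, in the order in which they are met. Let $\sigma_i=1$ if the geodesic follows the direction of $m_i$, let $\sigma_i=-1$ otherwise, and set
\[
 \Pi(o,o')=f_{m_1}^{\sigma_1}f_{m_2}^{\sigma_2}\cdots f_{m_K}^{\sigma_K}.
\]
Since $T$ is a tree, $\Pi(o,o')\Pi(o',o'')=\Pi(o,o'')$. Also, $\Pi(go,go')=\bar g\,\Pi(o,o')\bar g^{-1}$. Therefore
\[
 \rho(g)=\Pi(o,go)\,\bar g
\]
defines an action of $G$ on $\RR$, which is a lift of an action on $S^1=\RR/\ZZ$. Replacing the base vertex $o$ by $o'$ conjugates $\rho$ by $\Pi(o',o)$.

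\subsection*{A weight function on $G$}

Recall that the translation number of an increasing homeomorphism $f$ of $\RR$ commuting with $x\mapsto x+1$ is $\tau(f)=\lim_{N\to\infty}f^N(0)/N$. It is invariant under conjugation by such homeomorphisms, and
\begin{equation}\label{e:defect}
 \tau(f^n)=n\tau(f), \qquad |\tau(ff')-\tau(f)-\tau(f')|\leq 1
\end{equation}
(see~\cite[Chapter~2]{calegari:scl}). For the action $\rho$, translation numbers can be read from the tree.

Say that a mark $m'$ \emph{blocks} a mark $m$ if $m'$ is a ceiling below $m$ or a floor above $m$. Let $g$ be hyperbolic. A mark $m$ on the axis of $g$ is \emph{turning} if, in each of the two directions along the axis, there is a mark blocking $m$, and the nearest one has the type opposite to that of $m$. (If a string is pulled taut over the floors and under the ceilings, these are its local extrema.) The set of turning marks is invariant under $g$. A mark on the axis is \emph{positive} if it points in the direction in which $g$ translates, and \emph{negative} otherwise.

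\begin{proposition}\label{p:weight}
Define the weight of a hyperbolic element $g$ by
\[
 \omega(g)=\tfrac12\,\#(\textup{positive turning marks})-\tfrac12\,\#(\textup{negative turning marks}),
\]
where the marks on the axis of $g$ are counted modulo $\langle g\rangle$, and let $\omega(g)=0$ for elliptic $g$. Then, for every $g$ in $G$, the weight $\omega(g)$ is an integer and
\[
 \tau(\rho(g))=\omega(g).
\]
\end{proposition}

\begin{proof}
We are free to choose the base vertex $o$. If $g$ is elliptic, choose $o$ fixed by $g$. Then $\rho(g)=\bar g$ fixes $0$ and has translation number $0$.

Let $g$ be hyperbolic, choose $o$ on its axis, and let $m_1,\dots,m_K$ be the marks between $o$ and $g^No$. Then
\[
 \rho(g)^N(0)=f_{m_1}^{\sigma_1}\cdots f_{m_K}^{\sigma_K}(0).
\]
We follow the point $0$ as the marks act on it, starting with $m_K$. When $m_i$ is about to act, the height of the point is $0$ or belongs to $I_{m_j}$ for some $j>i$. It is therefore not in $I_{m_i}$, and (P) applies at every step.

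Call $m_i$ a \emph{switch} if it catches the point, the point is caught again afterwards, and the next mark to catch it has the opposite type. The first catch, if there is one, is made by a floor at the pole $0$. After a catch by $m_i$ at a pole $z$, the point lies between $z$ and $z+\sigma_i/2$. Hence the next catch takes place at $z$ if it is of the same type, and at $z+\sigma_i/2$ if it is of the opposite type. It follows that
\begin{equation}\label{e:trace}
 \Bigl|\,\rho(g)^N(0)-\frac12\sum_{m_i \text{ a switch}}\sigma_i\,\Bigr|<\frac12.
\end{equation}
Moreover, a switch is the last catch in a run of catches of the same type, so the types of the switches alternate.

We now identify the switches. Fix $i$ and consider the marks $m_j$ with $j>i$. One that does not block $m_i$ is a ceiling above $m_i$ or a floor below $m_i$, and it never takes the height of the point from one side of $I_{m_i}$ to the other. After a blocking ceiling acts the height is below $I_{m_i}$, and after a blocking floor acts it is above $I_{m_i}$. Initially it is below. Thus $m_i$ catches the point in exactly two cases:
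\begin{itemize}
\item[(a)] the nearest $m_j$ with $j>i$ that blocks $m_i$ exists and has the type opposite to that of $m_i$;
\item[(b)] $m_i$ is a floor and no $m_j$ with $j>i$ blocks it.
\end{itemize}
After a catch by $m_i$ the height is in $I_{m_i}$, so the next catch is made by the nearest $m_j$ with $j<i$ that blocks $m_i$. Hence every switch satisfying (a) is a turning mark. Conversely, a turning mark is a switch whenever its nearest blockers on both sides are among $m_1,\dots,m_K$. By periodicity, the number of turning marks among $m_1,\dots,m_K$ for which this fails is bounded independently of $N$.

At most one switch satisfies (b). Indeed, let $m_i$ be the first such switch to act, and let $m_j$ be the ceiling that makes the next catch, so that $m_j<m_i$. Every mark acting after $m_j$ is above $m_j$ or below $m_i$. It is thus blocked by one of the two, and does not satisfy (b).

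We conclude that the switches and the turning marks in $N$ periods of the axis coincide, up to a number of exceptions bounded independently of $N$. Dividing~\eqref{e:trace} by $N$ gives $\tau(\rho(g))=\omega(g)$. Since the switches alternate, the numbers of turning floors and of turning ceilings in $N$ periods differ by a bounded amount, so these numbers are equal in one period. The number of turning marks in a period is therefore even, and $\omega(g)$ is an integer.
\end{proof}

By Proposition~\ref{p:weight}, every weight extends linearly to an integer valued function on chains. We recall the standard estimate behind the easy half of Bavard duality~\cite{bavard}. A commutator is the product of an element and a conjugate of its inverse, so its weight is at most $1$ in absolute value by~\eqref{e:defect}. If $x_1\cdots x_k$ is a product of $q$ commutators, with $k\geq1$ and $2q+k\geq2$, repeated use of~\eqref{e:defect} gives
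\begin{equation}\label{e:genus}
 |\omega(x_1)+\dots+\omega(x_k)|\leq 2q+k-2
\end{equation}
(for $q=0$, use $x_k^{-1}=x_1\cdots x_{k-1}$). Applying this to conjugates of $g_1^N,\dots,g_k^N$ and dividing by $N$, we get $|\omega(c)|\leq 2\scl(c)$ for every chain $c$. Since $\omega(c)$ is an integer,
\begin{equation}\label{e:gap}
 \omega(c)\neq0 \qquad\text{implies}\qquad \scl(c)\geq\frac12.
\end{equation}

\subsection*{Four weights that isolate a word}

A subgroup $H$ of $G$ is \emph{relatively convex} if the set $G/H$ has a $G$-invariant linear order.

\begin{proposition}\label{p:four}
Let $w$ be a hyperbolic element that is not a proper power, and assume that $\langle w\rangle$ is relatively convex in $G$. There are four markings of $T$, with weights $\omega_{\eps,\eta}$ for $\eps,\eta\in\{1,-1\}$, such that
\[
 \sum_{\eps,\eta}\eps\eta\,\omega_{\eps,\eta}(w)=1
 \qquad\text{and}\qquad
 \sum_{\eps,\eta}\eps\eta\,\omega_{\eps,\eta}(v)=0
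\]
for every hyperbolic $v$ that has $\ell(v)\leq\ell(w)$ and is not conjugate to $w$ or $w^{-1}$.
\end{proposition}

\begin{proof}
Let $L$ be the axis of $w$, and call its translates $gL$ \emph{strands}. The stabilizer of $L$ is torsion-free and acts faithfully on $L$, so it is infinite cyclic. Since $w$ is not a proper power, it equals $\langle w\rangle$. The set of strands is thus identified with $G/\langle w\rangle$ and has an invariant linear order. At most $\ell(w)$ strands pass through any edge, because $G$ acts freely on the edges and $L$ has $\ell(w)$ edges modulo $\langle w\rangle$.

\emph{The markings.} Choose two distinct interior points $x_-$ and $x_+$ of one edge of $L$. Let $g_-L$ be the smallest and $g_+L$ the largest strand through this edge. For $g$ in $G$, declare $gx_-$ to be a floor \emph{owned} by the strand $gg_-L$, and $gx_+$ to be a ceiling owned by $gg_+L$. This is well defined, since the orbits of $x_-$ and $x_+$ are free and disjoint. By construction,
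\begin{itemize}
\item[(E)] the owner of a floor is the smallest strand through it, and the owner of a ceiling is the largest strand through it.
\end{itemize}
Direct each mark along its owner $gL$, in the direction in which $gwg^{-1}$ translates.

The marks owned by $L$ form one $\langle w\rangle$-orbit of floors $s_j=w^js_0$ and one $\langle w\rangle$-orbit of ceilings $t_j=w^jt_0$. We index them so that they appear along $L$ as
\[
 \dots,\ s_0,\ t_0,\ s_1,\ t_1,\ \dots~.
\]
The four markings differ only in their orders. Marks with different owners are always compared by comparing the owners. Given $\eps$ and $\eta$, the marks owned by $L$ are compared by the values of the injective function
\[
 r(s_j)=j(\eps-\eta\sqrt2), \qquad r(t_j)=j(\eps-\eta\sqrt2)+\eps.
\]
This order is invariant under $w$, so it can be transported by $G$ to the other strands. We obtain an invariant linear order on all marks, in which, for every $j$,
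\begin{equation}\label{e:bits}
 t_j<s_j \iff \eps=-1, \qquad\qquad t_j<s_{j+1} \iff \eta=-1.
\end{equation}

\emph{The weights of $w$.} By (E), a ceiling that lies on $L$ and is not owned by $L$ is above all marks owned by $L$ and above all floors on $L$. It therefore blocks no mark owned by $L$. No floor on $L$ blocks it, so it is not turning. The same holds, symmetrically, for floors that lie on $L$ and are not owned by $L$. Hence only the marks $s_j$ and $t_j$ matter, and all of them are positive.

If $\eps=\eta=-1$, then by~\eqref{e:bits} each of these marks is blocked by both of its neighbors, so all are turning and the weight of $w$ is $1$. Conversely, suppose that $s_j$ is turning. One of the floors $s_{j-1}$ and $s_{j+1}$ is above $s_j$ and blocks it. The ceiling that lies between this floor and $s_j$ must then block $s_j$ as well. That ceiling is below both of its neighbors, and~\eqref{e:bits} gives $\eps=\eta=-1$. In the same way, if $t_j$ is turning, then some floor is above both of its neighbors, and again $\eps=\eta=-1$. Thus $\omega_{-1,-1}(w)=1$ and the other three weights of $w$ are $0$. This proves the first equality.

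\emph{The weights of $v$.} We claim that no strand owns three marks on the axis of $v$. Suppose otherwise. After conjugating $v$, we may assume that the strand is $L$. The intersection of $L$ with the axis of $v$ is connected, so it contains three consecutive marks owned by $L$, and hence a segment $[m,wm]$ whose endpoints are marks of the same type owned by $L$. Replacing $v$ by $v^{-1}$ if needed, assume that $v$ translates along this segment in the same direction as $w$. Since $\ell(v)\leq\ell(w)$, both $vm$ and $v^{-1}wm$ lie in $[m,wm]$, and therefore on $L$. These two marks have the same type as $m$, and their owners are $vL$ and $v^{-1}L$. If they are ceilings, (E) gives
\[
 L\leq vL \qquad\text{and}\qquad L\leq v^{-1}L,
\]
and if they are floors it gives the two opposite inequalities. In either case the invariance of the order forces $vL=L$. Then $v$ is a power of $w$, so $v=w^{\pm1}$, a contradiction.

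Now let $m$ be a mark on the axis of $v$. Whether $m$ is turning depends only on how $m$ compares with the other marks on this axis. By the claim, at most one of them has the same owner as $m$. If there is one, then it and $m$ are consecutive among the marks of that owner, and by~\eqref{e:bits} their comparison depends on $\eps$ alone or on $\eta$ alone. All other comparisons with $m$ are the same in the four markings. The contribution of $m$ to $\omega_{\eps,\eta}(v)$ is thus independent of at least one of $\eps$ and $\eta$, and it cancels in the sum with coefficients $\eps\eta$. This proves the second equality.
\end{proof}

\subsection*{The gap in free groups}

Every hyperbolic element is a power of a hyperbolic element that is not a proper power. After collecting terms, any chain in $G$ therefore takes the form
\begin{equation}\label{e:normal}
 c=c_0+n_1w_1+\dots+n_pw_p,
\end{equation}
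where $c_0$ is a combination of elliptic elements, the $n_i$ are nonzero integers, the $w_i$ are hyperbolic and not proper powers, and $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\neq j$.

\begin{theorem}\label{t:free}
Let $c$ be a nonzero integral chain in a free group $F$. There is an action of $F$ on $\RR$, by increasing homeomorphisms commuting with $x\mapsto x+1$, in which every element has an integer translation number and $c$ has a nonzero translation number. In particular,
\[
 \scl(c)\geq\frac12.
\]
\end{theorem}

\begin{proof}
By retracting onto a free factor of finite rank that contains the terms of $c$, we may assume that $F$ is countable. Let $T$ be its Cayley tree. Only the identity is elliptic, so $p\geq1$ in~\eqref{e:normal}. Number the terms so that $w=w_1$ has the largest translation length.

The group $F$ has a two-sided order~\cite{vinogradov}, and conjugation preserves its restriction to the conjugacy class of $w$. The centralizer of $w$ is $\langle w\rangle$, so $\langle w\rangle$ is relatively convex. Proposition~\ref{p:four} now gives
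\[
 \sum_{\eps,\eta}\eps\eta\,\omega_{\eps,\eta}(c)=n_1\neq0.
\]
Hence $\omega_{\eps,\eta}(c)\neq0$ for one of the four markings. The corresponding action has the required properties by Proposition~\ref{p:weight}, and the inequality follows from~\eqref{e:gap}.
\end{proof}

The alternating sum of the four weights may have defect as large as $4$, so using it directly would only recover Tao's constant $1/8$. The improvement comes from the fact that each summand separately has defect at most $1$ and integer values. Note also that the proof applies to every expression~\eqref{e:normal} with $p\geq1$, so no such expression is the zero chain.

\begin{corollary}\label{c:powers}
Suppose that $x_1^nx_2^n\cdots x_k^n$ is a product of $q$ commutators in a free group, where $n,k\geq1$, $q\geq0$, and $n\geq 2q+k-1$. Then the chain $x_1+\dots+x_k$ is zero. That is, for every nontrivial $w$ that is not a proper power, the exponents $e_i$ for which $x_i$ is conjugate to $w^{e_i}$ add up to $0$.
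\end{corollary}

\begin{proof}
The case $k=1$, $q=0$ is trivial. In the other cases, if the chain is not zero, then the weight provided by Theorem~\ref{t:free} and the inequality~\eqref{e:genus} give $n\leq 2q+k-2$.
\end{proof}

For $k=1$ this is due to Duncan and Howie~\cite{duncan-howie}. For $q=0$ the bound is sharp for every $n$, since
\[
 (aba^{-1})^n(a^2ba^{-2})^n\cdots(a^nba^{-n})^n\,a^n\,(b^{-n}a^{-1})^n=1
\]
is a relation among $n+2$ powers in $F(a,b)$, and the chain $nb+a-ab^n$ is not zero.

\subsection*{The gap in surface groups and free products}

Let $S$ be the fundamental group of a closed orientable surface of genus at least $2$. It is a tower over a nonabelian free group $F$, and its nontrivial elements have cyclic centralizers. The theorem of Louder and Touikan on towers~\cite{louder-touikan} therefore provides a sequence of homomorphisms $S\to F$ with the following two properties. Every finite set of pairwise nonconjugate elements is eventually sent to pairwise nonconjugate elements, and every nontrivial element that is not a proper power is eventually sent to an element that is not a proper power.

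\begin{corollary}\label{c:surface}
The conclusions of Theorem~\ref{t:free} hold for every nonzero integral chain in $S$.
\end{corollary}

\begin{proof}
In $S$, every nontrivial element is a power of an element that is not a proper power, and no nontrivial element is conjugate to its inverse. A nonzero chain thus has the form $n_1w_1+\dots+n_pw_p$, where $p\geq1$, the $n_i$ are nonzero, and the $2p$ elements $w_i^{\pm1}$ are pairwise nonconjugate and are not proper powers. A suitable homomorphism $S\to F$ preserves these properties, so the image of the chain is not zero. Compose this homomorphism with the action given by Theorem~\ref{t:free}.
\end{proof}

For free products we need an order on the strands that does not come from a two-sided order on the group. We obtain it from the relative stackings of Chen and Lodha~\cite{chen-lodha}. Recall that a free product of left orderable groups is left orderable~\cite{vinogradov,dicks-sunic}.

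\begin{proposition}\label{p:convex}
Let $G=A*B$, where $A$ and $B$ are countable and left orderable. If $w$ is not a proper power and is not conjugate into $A$ or $B$, then $\langle w\rangle$ is relatively convex in $G$.
\end{proposition}

\begin{proof}
After conjugation, $w=a_1b_1\cdots a_nb_n$, with $a_i\in A\setminus\{1\}$ and $b_i\in B\setminus\{1\}$. Chen and Lodha prove that, under our hypotheses, there are a right action of $G$ on $\RR$ by increasing homeomorphisms and a point $x$ fixed by $w$ whose images under the $2n$ prefixes $a_1,a_1b_1,\dots,w$ are pairwise distinct. The stabilizer $H$ of $x$ contains $w$, and it is relatively convex by way of the embedding $gH\mapsto x\cdot g^{-1}$.

The edges of the Bass--Serre tree $T$ of $A*B$ are the elements of $G$, and the prefixes of $w$ make up one period of the axis of $w$. The cosets $Hu$ of these prefixes $u$ are distinct. Hence the period projects to a closed path in $H\backslash T$ that crosses each of its edges exactly once. Any such edge is nonseparating and has trivial edge group. Removing it from the quotient graph of groups gives a decomposition $H=H_0*\langle t\rangle$ in which $w=ht^{\pm1}h'$, with $h,h'\in H_0$. Therefore $H=H_0*\langle w\rangle$.

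By a result of Antol\'in, Dicks and \v{S}uni\'c~\cite{ads}, every free factor of a left orderable group is relatively convex in it. Thus $H/\langle w\rangle$ has an $H$-invariant order. Order $G/\langle w\rangle$ first by the images in $G/H$, and within each fiber by the order transported from $H/\langle w\rangle$.
\end{proof}

\begin{theorem}\label{t:products}
Let $G=G_1*\dots*G_k$, for some $k\geq2$, be a free product of countable left orderable groups. Let $c$ be an integral chain in $G$ that is not equal to a combination of elements of the factors. Then the conclusions of Theorem~\ref{t:free} hold for $c$. In particular, $\scl(c)\geq1/2$.
\end{theorem}

\begin{proof}
For $k=2$, let $T$ be the Bass--Serre tree. The elliptic elements are conjugate into the factors, so $p\geq1$ in~\eqref{e:normal}. By Proposition~\ref{p:convex}, we may apply Proposition~\ref{p:four} to a term $w_1$ of largest translation length. All weights vanish on $c_0$, so the alternating sum of the four weights of $c$ is $n_1\neq0$, and we conclude as before.

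For $k>2$, write $G=G_1*B$, with $B=G_2*\dots*G_k$. Either the case of two factors applies, or $c=c'+c''$, with $c'$ a chain in $G_1$ and $c''$ a chain in $B$. In the latter case $c''$ is not a combination of elements of $G_2,\dots,G_k$. Apply induction to $c''$ and compose the resulting action with the retraction $G\to B$.
\end{proof}

The constant $1/2$ is optimal in all of these groups, provided that they are not abelian and at least two of the factors in Theorem~\ref{t:products} are nontrivial. Indeed, for any elements $a$ and $b$, the chain $a+b-ab$ bounds a pair of pants and the commutator $[a,b]$ bounds a one-holed torus, so both have $\scl$ at most $1/2$. In a free product take the former, with nontrivial $a$ and $b$ from different factors. In a free or surface group take any nontrivial commutator.

Theorem~\ref{t:free} also sharpens Tao's bound $1/(8d)$ for elements of a group $G$ with a free subgroup $F$ of index $d$. Suppose that no positive power of $g\in G$ is conjugate to a negative power of $g$. The lifts of $g$ to the cover corresponding to $F$ form a chain in $F$ with $\scl$ equal to $d\cdot\scl(g)$, by the finite index formula~\cite[Section~2.6]{calegari:scl}. The terms of this chain are conjugate in $G$ to positive powers of $g$, so they cannot cancel. Hence $\scl(g)\geq 1/(2d)$. Equality holds, with $d=6$, for the product of the two generators of $\ZZ/2*\ZZ/3$, which has $\scl$ equal to $1/12$.

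The last example shows that Theorem~\ref{t:products} fails for factors with torsion. We do not know whether its bound holds for arbitrary torsion-free factors, as it does for single elements. Our proof uses orderability to obtain an invariant order on the strands, and does not cover that case.

\end{document}
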